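\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\R}{{\mathcal R}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Extreme values of Dirichlet $L$-functions]{Upper bounds of the conjectured size \\ for extreme values of Dirichlet $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
There are $Q^{2+o(1)}$ primitive characters whose conductor is a prime of size $Q$. We show that at most $Q^{1+o(1)}$ of them violate Littlewood's conjectured bound $|L(1,\chi)|\le(1+o(1))e^\gamma\log\log Q$, and that at most $Q^{3-2\sigma+\eps}$ violate Montgomery's conjectured bound for $\log L(\sigma,\chi)$. We use this to find the true size of the maximum in several complete families. Littlewood's conjecture holds for almost all $L(1+it,\chi)$ up to height $Q^{1-\eps}$, and for all characters to a typical prime modulus at a typical small height. The conjectures of Montgomery and of Granville and Soundararajan hold for the twists of a typical Dirichlet $L$-function, with constants that approach the predicted ones. The results are unconditional, and the upper bounds are stronger than those that the generalized Riemann hypothesis is known to give.
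\end{abstract}

\maketitle

\section{Introduction}

Soundararajan's resonance method \cite{S}, with the long resonators of Aistleitner \cite{A} and of Bondarenko and Seip \cite{BS1}, is the main source of large values of $\zeta(s)$. Write $\log_j$ for the $j$-fold iterated logarithm and set
\[ V_\sigma(T):=\frac{(\log T)^{1-\sigma}}{(\log_2T)^\sigma},\qquad 1/2<\sigma\le 1. \]
For $\sigma<1$, Montgomery \cite{M2} proved that $\log|\zeta(\sigma+it)|$ reaches a constant times $V_\sigma(T)$ below height $T$. Bondarenko and Seip \cite{BS2} improved the constant and made the bound uniform in $\sigma$. On the $1$-line, $|\zeta(1+it)|$ reaches $e^\gamma(\log_2T+\log_3T+O(1))$ \cite{AMM}. There are similar results for the characters to a prime modulus \cite{AMMP}.

The Riemann hypothesis gives only the upper bounds $O((\log T)^{2-2\sigma}/\log_2T)$ and $(2+o(1))e^\gamma\log_2T$, respectively. Montgomery conjectured that his lower bound has the right order, and Littlewood suggested that the factor $2$ should be $1$ (see \cite{GS2}). Lamzouri \cite[Remark 2]{La} and Granville and Soundararajan \cite{GS2} made the finer predictions
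\begin{align}
\max_{T\le t\le 2T}\log|\zeta(\sigma+it)|&=(C_\sigma+o(1))V_\sigma(T),\label{conj1}\\
\max_{T\le t\le 2T}|\zeta(1+it)|&=e^\gamma(\log_2T+\log_3T+C_1+o(1)).\label{conj2}
\end{align}
Here, with $I_0$ the modified Bessel function,
\begin{align*}
C_\sigma&:=\sigma^{-2\sigma}(1-\sigma)^{\sigma-1}\Big(\int_0^\infty \frac{\log I_0(u)}{u^{1+1/\sigma}}\,du\Big)^{\sigma}\qquad(\sigma<1),\\
C_1&:=1-\log 2+\int_0^2\frac{\log I_0(u)}{u^2}\,du+\int_2^\infty\frac{\log I_0(u)-u}{u^2}\,du .
\end{align*}
The paper \cite{BS2} ends by asking what the true growth is. We will answer this question for certain complete families of Dirichlet $L$-functions, by using long resonators to prove \emph{upper} bounds.

Each of our families depends on a parameter, and we must discard a small proportion of its values. We do not prove \eqref{conj1} or \eqref{conj2} for $\zeta(s)$ itself, and we obtain nothing on the critical line. We also fall short of treating every character modulo $q$ at the point $s=1$: for a typical $q$, we cannot rule out $q^{o(1)}$ exceptions.

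\section{Statement of main results}

Let $\F(Q)$ be the set of nonprincipal characters to prime moduli in $(Q,2Q]$, so that $|\F(Q)|\asymp Q^2/\log Q$. To treat large and small values on the $1$-line together, we put
\[ \tau_+(t,\chi):=e^{-\gamma}|L(1+it,\chi)|,\qquad \tau_-(t,\chi):=\frac{e^{-\gamma}\zeta(2)}{|L(1+it,\chi)|}. \]
Statements involving $\pm$ hold for both signs.

\begin{thm}\label{count}
Let $Q$ be sufficiently large and $1\le T\le Q$.

{\rm(a)} There is an absolute constant $K$ such that, for $2\le A\le\log_2Q$, all but at most $TQ^{1+2/A}$ characters in $\F(Q)$ satisfy
\[ \max_{|t|\le T}\tau_\pm(t,\chi)\le\log_2Q+\log_3Q+A+K. \]

{\rm(b)} Fix $1/2<\sigma<1$ and $\eps>0$. All but at most $TQ^{3-2\sigma+\eps}$ characters in $\F(Q)$ satisfy
\[ \max_{|t|\le T}|\log L(\sigma+it,\chi)|\ll_{\sigma,\eps}V_\sigma(Q). \]
\end{thm}

For comparison, consider the number of $\chi$ with $\tau_+(0,\chi)>(1+\delta)\log_2Q$. Under the generalized Riemann hypothesis (GRH), Littlewood's theorem \cite{Li} shows that there are none if $\delta>1$, but it says nothing if $\delta<1$. Linnik's large sieve argument gives the bound $Q^{2/(1+\delta)+o(1)}$, and the distribution theorem of \cite[Section 7]{GS2} gives $Q^{2-c}$ for a small $c>0$. Theorem~\ref{count} gives $Q^{1+o(1)}$ for every $\delta>0$, which is the square root of the size of the family. In the other direction, see \cite{AMMP,DYZZ} for characters with $\tau_\pm(0,\chi)\ge\log_2Q+\log_3Q-O(1)$.

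Our next theorem proves Littlewood's conjecture in two settings. Here and below $q$ runs through the primes in $(Q,2Q]$, and $\max_\chi$ is taken over \emph{all} nonprincipal characters modulo $q$. ``Almost all'' means all but a proportion that tends to $0$ as $Q\to\infty$.

\begin{thm}\label{little}
{\rm(a)} Fix $0<\theta<1$. For almost all $\chi$ in $\F(Q)$,
\[ \max_{|t|\le Q^\theta}\tau_\pm(t,\chi)=(1+o(1))\log_2Q. \]

{\rm(b)} Suppose that $1\le T\le Q$ and $\log T\log_2Q/\log Q\to\infty$. For almost all pairs $(q,t)$ with $|t|\le T$,
\[ \max_\chi\tau_\pm(t,\chi)=(1+o(1))\log_2Q. \]
\end{thm}

In (b) we may take $T=Q^{o(1)}$. The family then has $q-2$ members, each of analytic conductor $q^{1+o(1)}$.

We obtain more precise results if the shift $t$ is replaced by a fixed character $\psi$.

\begin{thm}\label{twist}
Fix $1/2<\sigma\le1$ and $B>(2-2\sigma)/(2\sigma-1)$. For almost all pairs $(q,\psi)$ with $\psi$ in $\F(Q^B)$, we have
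\begin{align*}
\max_\chi\big(\pm\log|L(\sigma,\chi\psi)|\big)&\asymp_{\sigma,B} V_\sigma(Q)&&\text{if }\sigma<1,\\
\max_\chi\tau_\pm(0,\chi\psi)&=\log_2Q+\log_3Q+O_B(1)&&\text{if }\sigma=1.
\end{align*}
\end{thm}

On the $1$-line every $B>0$ is allowed. When $B$ is large, we recover the constants in \eqref{conj1} and \eqref{conj2}.

\begin{thm}\label{sharp}
Given $1/2<\sigma\le 1$ and $\eps>0$, there is a number $B_0$ with the following property. For fixed $B\ge B_0$ and almost all pairs $(q,\psi)$ with $\psi$ in $\F(Q^B)$,
\begin{align*}
\Big|\max_\chi\big(\pm\log|L(\sigma,\chi\psi)|\big)-C_\sigma V_\sigma(Q)\Big|&\le\eps V_\sigma(Q)&&\text{if }\sigma<1,\\
\Big|\max_\chi\tau_\pm(0,\chi\psi)-\log_2Q-\log_3Q-C_1\Big|&\le\eps&&\text{if }\sigma=1.
\end{align*}
\end{thm}

The nearest earlier results are the distribution theorems of \cite{GS2,La}, recently extended for quadratic characters under GRH in \cite{DFW}. Their range of validity ends before the largest values in the family are reached.

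We define $\log L(s,\chi)$ by continuation along the horizontal line from the right, and we count $\chi$ as exceptional if a zero prevents this. The letters $p$, $q$, $\ell$ denote primes, and $\omega=\pm1$ is a sign.

\section{Averaging over the modulus---general considerations}

The difficult primes in the Euler product are those between $\log Q\log_2Q$ and $(\log Q)^2$. To detect a bias among them, we must raise a sum over these primes to a high power. The resulting Dirichlet polynomial is far too long for the large sieve, but it is very sparse. We therefore use a mean value estimate in which the length enters only logarithmically.

For $Y\ge3$, let $\T^Y$ be the torus of points $z=(z_p)_{p\le Y}$ with $|z_p|=1$, equipped with its Haar probability measure. By multiplicativity, $z(x)$ is defined for all positive rationals $x$ composed of primes $p\le Y$, and Fourier series take the form $F(z)=\sum_x\widehat F(x)z(x)$. For $x=m/n$ in lowest terms, put $h(x):=\log mn$. If $F$ is a trigonometric polynomial, let $h(F)$ be the largest $h(x)$ among its frequencies, and set $\|F\|_A:=\sum_x|\widehat F(x)|$.

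We call $r$ \emph{admissible} if it is a prime or a product of two distinct primes, and has no prime factor $\le Y$. We identify a character $\chi$ modulo $r$ with the point $(\chi(p))_{p\le Y}$, and write $\chi_t$ for the point $(\chi(p)p^{-it})_{p\le Y}$. Let $\E_r$ denote the average over all $\chi$ modulo $r$. By orthogonality, we have for every $w$ in $\T^Y$ that
\begin{equation}\label{orth}
\Big|\E_rF(w\chi)-\int F\Big|\le\Delta_r(F):=\sum_{m/n\ne1,\ r\mid m-n}|\widehat F(m/n)|.
\end{equation}

\begin{lem}\label{mean}
Let $\R$ be a finite set of admissible moduli.

{\rm(i)} For every trigonometric polynomial $F$, we have $\sum_{r\in\R}\Delta_r(F)\le h(F)^2\|F\|_A$.

{\rm(ii)} Given numbers $D_p\ge1$, let $\kappa$ be the density of the uniform distribution on the box $\{z:|\arg z_p|\le\pi/D_p,\ p\le Y\}$. For every $f$ in $L^2(\T^Y)$,
\[ \sum_{r\in\R}\int\Big|\E_r(f*\kappa)(z\chi)-\int f\Big|^2dz\le\Big(\sum_{p\le Y}D_p\log p\Big)^2\|f\|_2^2. \]
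\end{lem}

\begin{proof}
If $x=m/n\neq1$, then $m-n$ has at most $h(x)$ prime factors exceeding $Y$. It is therefore divisible by at most $h(x)^2$ admissible moduli, and this proves (i). By Parseval's identity, the same count bounds the sum in (ii) by $\sum_xh(x)^2|\widehat\kappa(x)\widehat f(x)|^2$. If $x=\prod p^{v_p}$, then $|v_p\widehat\kappa(x)|\le D_p$ for every $p$. Hence $h(x)|\widehat\kappa(x)|\le\sum D_p\log p$, and (ii) follows.
\end{proof}

The count of prime divisors in (i) is a classical device. It was used for moments of short Euler products by Granville and Soundararajan \cite[Section 7]{GS2}, and for lower bounds by resonance by Dong, Yang, Zhao, and Zhou \cite{DYZZ}. Part (ii) is a form of the leftover hash lemma \cite{ILL}.

We next pass from $L$-functions to trigonometric polynomials. From now on $R$ is large and
\[ 1/2<\sigma\le1,\qquad 1-\sigma<\beta\le1/2. \]
We put $\alpha:=1-\beta$ if $\sigma<1$, and $\alpha:=9/10$ if $\sigma=1$. We also set
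\[ b:=\frac3{\sigma-\alpha},\qquad Y:=(\log R)^b,\qquad P(z):=\sum_{2\le n\le Y}\frac{\Lambda(n)z(n)}{n^\sigma\log n}. \]
Implied constants may depend on $\sigma$ and $\alpha$. In particular, they do not depend on $\beta$ when $\sigma=1$. Adding the prime powers $p^k>Y$ with $p\le Y$ changes $P$ by $O(Y^{1/2-\sigma})$, so that
\begin{equation}\label{euler}
P(z)=-\sum_{p\le Y}\log(1-z_pp^{-\sigma})+O(1/\log R).
\end{equation}

\begin{lem}\label{short}
Let $1\le T\le R$. All but $TR^{1+2\beta}(\log R)^{O(1)}$ primitive characters with conductor in $(R,4R]$ satisfy
\begin{equation}\label{approx}
\log L(\sigma+it,\chi)=P(\chi_t)+O(1/\log R)\qquad\text{for all }|t|\le T.
\end{equation}
If $\sigma=1$, the number of exceptions is at most $R^{9/11}(\log R)^{O(1)}$.
\end{lem}

\begin{proof}
Suppose that $L(s,\chi)$ has no zero with $\re s\ge\alpha$ and $|\operatorname{Im}s|\le T+Y+3$. By \cite[Lemma 8.2]{GS1}, the difference $\log L(\sigma+it,\chi)-P(\chi_t)$ is then $\ll Y^{\alpha-\sigma}(\log Y)^2\log R$, which gives \eqref{approx}. By Montgomery's zero density theorem \cite[Theorem 12.2]{M1}, the number of remaining characters is at most
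\[ (R^2T)^{3(1-\alpha)/(2-\alpha)}(\log R)^{O(1)}. \]
If $\sigma=1$, the exponent is $3/11$. If $\sigma<1$, it is $3\beta/(1+\beta)$, which is at most $1/2+\beta$ because $(1-\beta)(1-2\beta)\ge0$.
\end{proof}

\section{Long resonators and proof of Theorem~\ref{count}}

\subsection{Cancellation in blocks of primes}
Let $\R$ be a set of admissible moduli in $(R,4R]$, and let $N$ be a parameter with $\sqrt{\log R}\le N\le\log R$. As in \cite{BS1,BS2}, we split the primes into blocks. Put $y_j:=e^jN\log N$. For the integers $j\ge1$ with $y_{j-1}<Y$, all of which satisfy $j\le\log Y$, let
\[ a_j:=\sum_{y_{j-1}<p\le y_j}p^{-\sigma},\qquad S_j(z):=\sum_{y_{j-1}<p\le\min(y_j,Y)}z_pp^{-\sigma}. \]
Since $\log y_j\ll\log N$, the number $n_j$ of primes in $(y_{j-1},y_j]$ is $\gg e^jN$. Each of these primes satisfies $p^{-\sigma}\le ea_j/n_j$. Write $S_j(z)^k=\sum_mb_mz(m)$. There is then a positive integer $j_0$, depending only on $b$, such that
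\begin{equation}\label{coeff}
\sum_mb_m\le a_j^k,\qquad 0\le b_m\le k!\Big(\frac{ea_j}{n_j}\Big)^k\le e^{-(j-j_0)k}a_j^k\qquad(1\le k\le2N).
\end{equation}

The following proposition interpolates between the trivial bound ($\beta=0$) and square root cancellation ($\beta=1/2$).

\begin{prop}\label{blocks}
Fix $w$ in $\T^Y$. All but $R^2e^{-(1-2\beta)N}(\log R)^{O(1)}$ characters $\chi$ to moduli in $\R$ satisfy
\begin{equation}\label{good}
|S_j(w\chi)|\le a_j\min\big(1,e^{-\beta(j-j_0)}\big)\qquad\text{for all }j.
\end{equation}
\end{prop}

\begin{proof}
It suffices to consider a single $j>j_0$. We take the resonator $S_j^k$ with $k:=\lceil N/(j-j_0)\rceil$, and put $F:=|S_j|^{2k}$. By \eqref{coeff},
\[ \int F=\sum_m b_m^2\le e^{-N}a_j^{2k},\qquad\|F\|_A\le a_j^{2k},\qquad h(F)\le4N\log Y. \]
Hence \eqref{orth} and Lemma~\ref{mean}(i) give
\[ \sum_{r\in\R}\E_rF(w\chi)\le\big(4Re^{-N}+(4N\log Y)^2\big)a_j^{2k}\le Re^{-N}(\log R)^{O(1)}a_j^{2k}. \]
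We have $(j-j_0)k\le N+j$ and $e^j\le Y$. If \eqref{good} fails for this $j$, it follows that
\[ F(w\chi)\ge e^{-2\beta(j-j_0)k}a_j^{2k}\ge e^{-2\beta N}Y^{-1}a_j^{2k}. \]
Since there are at most $4R$ characters to each modulus, the result follows.
\end{proof}

\subsection{Summing over the blocks}
We will need Theorem~\ref{count} for admissible moduli, in the following form.

\begin{prop}\label{upper}
Let $1\le T\le R$. If $\sigma=1$, assume that $\beta\ge1/(2\log_2R)$. All but $TR^{1+2\beta}(\log R)^{O(1)}$ primitive characters with conductor in $\R$ satisfy \eqref{approx} and, for all $|t|\le T$,
\begin{align*}
|\log L(\sigma+it,\chi)|&\ll V_\sigma(R)&&\text{if }\sigma<1,\\
\tau_\pm(t,\chi)&\le\log_2R+\log_3R+1/\beta+O(1)&&\text{if }\sigma=1.
\end{align*}
\end{prop}

\begin{proof}
We take $N=\log R$ and discard the exceptions to Lemma~\ref{short}. The derivative of $P(\chi_t)$ with respect to $t$ is $O(Y)$, so it suffices to consider the points $t$ in $Y^{-2}\mathbb Z\cap[-T,T]$. For each of them we apply Proposition~\ref{blocks} with $w_p=p^{-it}$. The total number of exceptions is acceptable, and we may thus assume that \eqref{good} holds.

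Let $\sigma<1$. Then $\sum_{p\le y_0}p^{-\sigma}\ll V_\sigma(R)$ and $a_j\ll e^{j(1-\sigma)}V_\sigma(R)$. Since $\beta>1-\sigma$, the bounds \eqref{good} add up to $O(V_\sigma(R))$. The prime powers contribute $O(1)$.

Now let $\sigma=1$, and put $\lambda:=\log y_0=\log_2R+\log_3R$. We bound the Euler factors with $p\le y_0$ trivially. By \eqref{euler}, \eqref{approx}, and Mertens's theorem,
\begin{equation}\label{mertens}
\tau_\pm(t,\chi)\le\lambda\exp\Big(\sum_j|S_j(\chi_t)|+O(1/\lambda)\Big).
\end{equation}
The prime number theorem gives $a_j\le(\lambda+j-1)^{-1}+O(\lambda^{-2})$. The weights $\min(1,e^{-\beta(j-j_0)})$ lie in $[0,1]$, and their sum is at most $U:=\lceil j_0+1/\beta\rceil\ll\lambda$. Therefore
\[ \sum_j|S_j(\chi_t)|\le\sum_{j=1}^U\frac1{\lambda+j-1}+O\Big(\frac1\lambda\Big)=\log\frac{\lambda+U}{\lambda}+O\Big(\frac1\lambda\Big). \]
Inserting this into \eqref{mertens}, we get $\tau_\pm(t,\chi)\le\lambda+U+O(1)$.
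\end{proof}

\begin{proof}[Proof of Theorem~\ref{count}]
Let $R=Q$, and let $\R$ consist of the primes in $(Q,2Q]$. For (a), take $\beta=1/(A+1)$. The power of $\log Q$ is absorbed because $2/A-2/(A+1)\ge(\log_2Q)^{-2}$. For (b), we may assume that $\eps$ is small, and we take $\beta=1-\sigma+\eps/3$.
\end{proof}

\section{Proofs of Theorems~\ref{little} and~\ref{twist}}

\subsection{A resonator for the lower bounds}
Let $y\le Y$ be large, and put $d_p:=\lceil2y/p\rceil$. We use the product of Fej\'er kernels
\[ W(z):=\prod_{p\le y}\ \sum_{|k|<d_p}\Big(1-\frac{|k|}{d_p}\Big)(\omega z_p)^k. \]
Then $W\ge0$ and $\int W=1$. Moreover,
\[ \|W\|_A=\prod_{p\le y}d_p\le e^{O(y/\log y)},\qquad h(W)\le\sum_{p\le y}d_p\log p\ll y\log y. \]
We compute
\[ M:=\int W\cdot\omega\re P=\sum_{p\le y}\ \sum_{k\ge1,\ p^k\le Y}\frac{\omega^{k+1}}{kp^{k\sigma}}\max\Big(0,1-\frac k{d_p}\Big). \]
If $\sigma<1$, then $M\gg y^{1-\sigma}/\log y$, since $d_p\ge2$. If $\sigma=1$, then $\sum_{p\le y}1/(pd_p)\ll1/\log y$, and so
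\[ M=-\omega\sum_{p\le y}\log(1-\omega/p)+O(1/\log y). \]

Suppose that a family of points $\chi_t$ satisfies \eqref{approx}, and that for some $c>0$ the averages of $W$ and of $W\re P$ over the family differ from the Haar integrals by $O(R^{-c})$. Then some member of the family has $\omega\re P(\chi_t)\ge M-O(R^{-c/2})$. For this member,
\begin{equation}\label{lower}
\begin{aligned}
\omega\log|L(\sigma+it,\chi)|&\gg y^{1-\sigma}/\log y&&\text{if }\sigma<1,\\
\tau_\omega(t,\chi)&\ge\log y-O(1)&&\text{if }\sigma=1.
\end{aligned}
\end{equation}

\subsection{Proof of Theorem~\ref{little}}
We take $\sigma=1$, $R=Q$, and $N=\log Q$.

We begin with the lower bounds, for which we choose $y=\log Q/(\log_2Q)^2$. If $F$ is either $W$ or $W\re P$, then $\|F\|_A$ and $e^{h(F)}$ are both $Q^{o(1)}$. Since $|\log x|\ge e^{-h(x)}$ for $x\ne1$, the average of $F(\chi_t)$ over $|t|\le Q^\theta$ is $\int F+O(Q^{-\theta+o(1)})$. By Lemma~\ref{short} and \eqref{lower}, this gives the lower bound in (a).

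For (b), we discard the $Q^{9/11+o(1)}$ primes $q$ that have a character violating \eqref{approx}. We have $\Delta_q(F)=0$, because $e^{h(F)}<Q$. The principal character contributes $O(Q^{-1+o(1)})$ to $\E_qF(\chi_t)$. Hence \eqref{lower} applies for every $|t|\le T$.

The upper bound in (a) follows from Theorem~\ref{count}(a), with a fixed $A>2/(1-\theta)$. For the upper bound in (b), fix a small $\delta>0$. We claim that for almost all $(q,t)$,
\begin{equation}\label{claim}
|S_j(\chi_t)|\le\delta a_j\qquad\text{for all $\chi$ modulo $q$ and all $j\ge\delta\log N$}.
\end{equation}
Given this, we have $\sum_j|S_j(\chi_t)|\ll\delta$. Then \eqref{mertens} yields $\tau_\pm(t,\chi)\le(1+O(\delta))\log_2Q$, which is what we need.

To prove \eqref{claim}, fix $j\ge\delta\log N$ and take $k:=\lceil3N/(j-j_0)\rceil\ll_\delta N/\log N$. Choose an integrable $\Phi\ge0$, with $\Phi\ge1$ on $[-1,1]$, such that $\int\Phi(x)e^{-iux}dx=0$ for $|u|\ge1$. We majorize the integral below by inserting $\Phi(t/T)$, and count divisors of $m-n$ as in Lemma~\ref{mean}. This gives
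\[ \sum_q\frac1T\int_{-T}^T\E_q|S_j(\chi_t)|^{2k}dt\ll Q\sum_mb_m^2+(2k\log Y)^2\sum_{|\log(m/n)|\le1/T}b_mb_n. \]
By \eqref{coeff}, the first term is at most $Q^{-2}a_j^{2k}$.

To bound the second term, write $S_j^k=S_j^{k-k'}S_j^{k'}$, where $k':=\lfloor\log T/(2\log Y)\rfloor\le k$. The integers occurring in $S_j^{k'}$ are at most $\sqrt T$, so an interval of length $2/T$ contains the logarithm of at most one of them. Applying \eqref{coeff} to both factors, we get for each $n$ that
\[ \sum_{m:\ |\log(m/n)|\le1/T}b_m\le e^{-(j-j_0)k'}a_j^k\le T^{-\delta/(4b)}a_j^k. \]
The set of $(q,t)$ for which \eqref{claim} fails at $j$ therefore has measure at most
\[ \delta^{-2k}QT^{1-\delta/(4b)}(\log Q)^{O(1)}. \]
Our assumption on $T$ implies that $\delta^{-2k}(\log Q)^{O(1)}=T^{o(1)}$. After summing over $j$, the measure is thus $o(QT/\log Q)$, as claimed.\qed

\subsection{Proof of Theorem~\ref{twist}}
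Put $R:=Q^{1+B}$. Let $\R$ consist of the products $q\ell$ of distinct primes $q$ in $(Q,2Q]$ and $\ell$ in $(Q^B,2Q^B]$. There are $\asymp_B Q^{1+2B}/(\log Q)^2$ pairs $(q,\psi)$. We may ignore those for which $\psi$ has modulus $q$. Each primitive character modulo $q\ell$ is of the form $\chi\psi$ for at most two pairs.

The condition on $B$ allows us to fix $\beta$ with
\[ 2-2\sigma<2\beta<\frac B{1+B}. \]
Then $R^{1+2\beta}\le Q^{1+2B-c}$ for some $c>0$. Consequently, for almost all pairs, \emph{no} character $\chi\psi$ with $\chi$ nonprincipal is an exception to Proposition~\ref{upper} with $T=1$. This proves the upper bounds, and it shows that \eqref{approx} holds throughout the family.

For the lower bounds, take $y=c'\log Q\log_2Q$, with $c'>0$ so small that $\|W\|_A\le Q^{1/8}$. Let $F$ be $W$ or $W\re P$. Lemma~\ref{mean}(i) shows that $\Delta_q(F)\le Q^{-1/4}$ for all but $Q^{3/8+o(1)}$ primes $q$. We apply \eqref{orth} with $w=\psi$ and remove the principal character, whose contribution is $O(Q^{-7/8+o(1)})$. The lower bounds now follow from \eqref{lower}.\qed

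\section{Proof of Theorem~\ref{sharp}}

We keep $R$ and $\R$ from the preceding proof, and we fix a sign $\omega$ and a small $\eps>0$. For a value $L$ of an $L$-function or Euler product at the point $\sigma$, put
\[ Z:=\frac{\omega\log|L|-\mu}{V_\sigma(Q)}. \]
Here $\mu:=0$ if $\sigma<1$. If $\sigma=1$, we choose $\mu$ so that
\[ \tau_\omega=(\log_2Q+\log_3Q)\exp(Z/\log_2Q), \]
and then $\tau_\omega=\log_2Q+\log_3Q+Z+o(1)$ for bounded $Z$. It therefore suffices to prove that $|\max_\chi Z(\chi\psi)-C_\sigma|\le6\eps$ for almost all pairs. We write $Z_y(z)$ for the value of $Z$ at $L=\prod_{p\le y}(1-z_pp^{-\sigma})^{-1}$.

We use the known tail of the random Euler product, in which the $z_p$ are independent and uniform on the circle and $p$ runs over all primes. For fixed $c$, with $c>0$ if $\sigma<1$, we have
\begin{equation}\label{model}
\operatorname{Prob}(Z>c)=Q^{-I(c)+o(1)},\qquad I(c):=\begin{cases}(c/C_\sigma)^{1/(1-\sigma)},&\sigma<1,\\ e^{c-C_1},&\sigma=1.\end{cases}
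\end{equation}
This is \cite[Theorem 1.9 and Remark 4]{La} for $\sigma<1$ and \cite[Sections 1 and 5]{GS2} for $\sigma=1$, in the present normalization. In both cases $I$ is strictly increasing and $I(C_\sigma)=1$.

\subsection{Removing the large primes}
Fix $\beta$ in $(1-\sigma,1/2)$. Put $N:=2\log Q/(1-2\beta)$, and assume that $B\ge2/(1-2\beta)$, so that $N\le\log R$. Lemma~\ref{short} with $T=1$ and Proposition~\ref{blocks} with $w=1$ have at most $Q^{2B}(\log R)^{O(1)}$ exceptions. Hence, for almost all pairs, \eqref{approx} and \eqref{good} hold for every $\chi\psi$ with $\chi$ nonprincipal.

Let $y:=y_J$, where $J$ is a large constant. Since $a_j\ll e^{j(1-\sigma)}V_\sigma(Q)$, we find that
\[ |Z(\chi\psi)-Z_y(\chi\psi)|\ll\sum_{j>J}e^{-(\beta+\sigma-1)j}+o(1), \]
with an implied constant independent of $B$.

In the random model, the variables $\log|1-z_pp^{-\sigma}|$ have mean zero and are $O(p^{-\sigma})$. Also $\sum_{p>y}p^{-2\sigma}\ll e^{-J(2\sigma-1)}V_\sigma(Q)^2/\log Q$. By Hoeffding's inequality, there is a $c>0$ such that
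\[ \operatorname{Prob}(|Z-Z_y|>\eps)\le2Q^{-c\eps^2e^{J(2\sigma-1)}}. \]
We can therefore fix $J$, independently of $B$, so that this probability is at most $Q^{-2}$ and
\begin{equation}\label{trunc}
|Z(\chi\psi)-Z_y(\chi\psi)|\le\eps.
\end{equation}
From now on we work on $\T^y$, where $|E|$ denotes the Haar measure of a set $E$. By \eqref{model}, there is an $\eta$ in $(0,1)$ such that
\begin{equation}\label{tails}
|\{Z_y>C_\sigma+2\eps\}|\le Q^{-1-\eta},\qquad|\{Z_y>C_\sigma-2\eps\}|\ge Q^{-1+\eta}.
\end{equation}

Let $\kappa$ be the kernel of Lemma~\ref{mean}(ii) on $\T^y$, with $D_p:=\lceil Dy/p\rceil$. If $\xi$ is in its support, then
\[ |Z_y(z\xi)-Z_y(z)|\ll\frac1{V_\sigma(Q)}\sum_{p\le y}\frac1{D_pp^{\sigma}}\ll\frac{e^{J(1-\sigma)}}{D}. \]
We fix $D$ so large that the left-hand side is at most $\eps$. Then
\[ \|\kappa\|_2^2=\prod_{p\le y}D_p\le e^{O_D(y/\log y)}\le Q^{B_1}, \]
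where $B_1$ depends only on $\sigma$ and $\eps$. We also note that $\sum_{p\le y} D_p\log p=(\log Q)^{O(1)}$.

\subsection{Twisting by a random point}
Define
\[ E_q:=\Big\{z\in\T^y:\ \big|\max_\chi Z_y(z\chi)-C_\sigma\big|>3\eps\Big\}. \]
We will show that the average of $|E_q|$ over $q$ tends to $0$. By \eqref{tails} and the union bound, the maximum exceeds $C_\sigma+3\eps$ on a set of measure at most $2Q^{-\eta}$.

For the other direction, let $f$ be the indicator function of $G:=\{Z_y>C_\sigma-2\eps\}$. Then $0\le f*\kappa\le1$, and $f*\kappa$ vanishes where $Z_y\le C_\sigma-3\eps$. If $\max_\chi Z_y(z\chi)<C_\sigma-3\eps$, only the principal character can contribute to $\E_q(f*\kappa)(z\chi)$. This average is then at most $1/(q-1)\le|G|/2$. By Chebyshev's inequality and Lemma~\ref{mean}(ii), the measures of the sets of such $z$ add up, over $q$, to at most
\[ \frac4{|G|^2}(\log Q)^{O(1)}|G|\le Q^{1-\eta}(\log Q)^{O(1)}=o(Q/\log Q). \]

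\subsection{Twisting by a character}
Let $\psi$ be a uniformly random character modulo $\ell$. Let $\xi$ and $\xi'$ be independent of $\psi$ and of each other, with density $\kappa$. The point $\psi\xi\xi'$ has density
\[ g_\ell(z)=\E_\ell(\kappa*\kappa)(z\overline\psi). \]
Lemma~\ref{mean}(ii) with $f=\kappa$ gives $\sum_\ell\|g_\ell-1\|_2^2\le Q^{B_1}(\log Q)^{O(1)}$. If $B\ge B_1+1$, the average of $\|g_\ell-1\|_2$ over the primes $\ell$ in $(Q^B,2Q^B]$ therefore tends to $0$.

If $|\max_\chi Z_y(\chi\psi)-C_\sigma|>5\eps$, then $\psi\xi\xi'$ lies in $E_q$. The proportion of such $\psi$ modulo $\ell$ is thus at most
\[ \int_{E_q}g_\ell\le|E_q|+\|g_\ell-1\|_2, \]
which tends to $0$ on average over $q$ and $\ell$. Together with \eqref{trunc}, this proves the theorem.\qed

\section{Concluding remarks}

A short computation gives $C_\sigma\sim(2\sigma-1)^{-1/2}$ as $\sigma\searrow1/2$. The constant obtained by resonance in \cite{BS2} grows only like $\sqrt{|\log(2\sigma-1)|}$. Theorem~\ref{sharp} shows that, for our families, the faster rate is the true one. It is this rate that fits the conjecture of Farmer, Gonek, and Hughes \cite{FGH} on the critical line.

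The exponent $1$ in Theorem~\ref{count}(a) is the limit of our argument. The proof of Proposition~\ref{blocks} applies equally well to $S_j(w\chi^2)$, and with $w=1$ every Legendre symbol is then an exception. To remove the last $q^{o(1)}$ characters for a typical $q$, one would need to use more about the primes than their size and multiplicative independence.

For $\zeta(s)$ there is no modulus to average over. The analogue of Lemma~\ref{mean} would be a sharp bound for the number of pairs of $(\log T)^{1+\delta}$-smooth integers with $|\log(m/n)|\le1/T$. The proof of Theorem~\ref{little}(b) saves only a factor $T^{c\delta}$ in this count, where one expects to save nearly $T$. This is also why we have no counterpart to Theorem~\ref{sharp} with the maximum taken over $t$.

\end{document}
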